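\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bI}{{\bf I}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}

\title{\bf Estimating Number of Factors with Subquadratic Memory: the Exact Minimal Signal Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With $n$ observations of $p$ variables, eigenvalue thresholding misses weak factors whose population correlation eigenvalues lie below $1+\sqrt{p/n}$. When the loadings are sparse, exhaustive search finds much weaker factors. The threshold is widely believed to be a computational barrier, but the evidence is conditional or confined to methods of a prescribed form. We prove unconditionally that it is the exact barrier for all algorithms whose number of passes over the data, multiplied by their bits of memory, is $o(p^2)$. For Gaussian errors and any fixed centered sub-Gaussian laws of loadings and factors, the output of such an algorithm has asymptotically the same distribution as if the factors below the threshold were absorbed into the errors. It therefore cannot count them better than a random guess. The factors above the threshold can be counted with $O(\log p)$ passes and $O(p\log p)$ bits, and $O(p^2)$ bits suffice to cross the threshold for sparse loadings. The main step shows, by analytic continuation in the signal strength, that the low-degree likelihood ratio governs every protocol with subquadratic communication among sufficiently many machines.
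\end{abstract}

\section{Introduction}

The number of common factors is usually read from the spectrum of a sample covariance or correlation matrix (Bai and Ng, 2002; Onatski, 2010). When $p/n\to\rho\in(0,\infty)$, Fan, Guo and Zheng (2019) count the bias-corrected correlation eigenvalues that exceed $1+\sqrt\rho$, the transition point of Baik, Ben Arous and P\'ech\'e (2005). They call this level the minimal signal strength. Their lower bound concerns estimators that look for a gap among sample eigenvalues. Whether any feasible method can do better has been studied in three lines of work.

The first line places no limit on computation. Onatski, Moreira and Hallin (2013) showed that eigenvalue tests have nontrivial power below the threshold, although they are not consistent there. If only a small fixed fraction of the loadings is nonzero, exhaustive search is consistent far below the threshold (Banks et al., 2018; Perry et al., 2018). So for structured loadings, $1+\sqrt\rho$ is not a statistical limit.

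The second line supports the conjecture, coming from statistical physics (Lesieur, Krzakala and Zdeborov\'a, 2015), that it is a computational limit for every fixed centered law of the loadings. Polynomials of low degree fail below it (Kunisky, Wein and Bandeira, 2019; Bandeira, Kunisky and Wein, 2020). Related estimation bounds hold for matrix--vector queries (Simchowitz, El Alaoui and Recht, 2018) and first order methods (Celentano, Montanari and Wu, 2020). These results prescribe the form of the procedure. Results for general procedures assume a hardness conjecture (Berthet and Rigollet, 2013; Moitra and Wein, 2023; Nagda and Wein, 2026). Hsieh et al.\ (2026) began the study of which concrete algorithms a low-degree bound rules out.

The third line limits memory. It needs no conjecture and allows arbitrary computations. Shamir (2014) obtained nearly quadratic bounds for very sparse correlation problems, and Dudeja and Hsu (2024) obtained multi-pass bounds for estimation in tensor PCA and related models. The closest results on detection are two recent ones. Garg et al.\ (2026) proved that detecting an $\ell$-sparse spike with $T$ passes and $s$ bits requires $Tsn=\Omega(p^{0.99}/\ell)$, which is no constraint when $n\asymp p$. Pensia et al.\ (2026) proved that detecting a two-component Gaussian mixture in one pass over $O(p)$ observations requires $\Omega(p^{5/4})$ bits. These bounds do not locate a sharp threshold in the signal strength.

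This paper has three contributions.
\begin{itemize}
\item Firstly, we determine how many factors can be found when $Ts=o(p^2)$. In the weak factor model of Section \ref{model}, with population correlation matrix $\bR$ and no factor exactly at the threshold, the answer is
\begin{equation}\label{Kstar}
K^*=\#\{j:\ \lim\lambda_j(\bR)>1+\sqrt\rho\}.
\end{equation}
The other factors are invisible in total variation, even if the laws of the loadings and factors are known (Theorem \ref{invisible}). No test with these resources has asymptotic power above its size against them. In particular, the power found by Onatski, Moreira and Hallin is also lost.

\item Secondly, we show that both the threshold and the resource bound are sharp. A streaming form of correlation thresholding estimates $K^*$ with $Ts=O(p\log^2p)$ (Theorem \ref{upper}). One pass with $O(p^2)$ bits detects a factor of any given strength if its loadings are sparse enough (Theorem \ref{quadratic}).

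\item Thirdly, we prove the low-degree prediction (Hopkins, 2018) for communication protocols in this model. If sufficiently many machines share the sample and exchange $o(p^2)$ bits, in any number of rounds, the likelihood ratio of their transcript is asymptotically the conditional expectation of the low-degree likelihood ratio (Theorem \ref{lowdeg}). This holds even when the two laws of the full data are asymptotically singular.
\end{itemize}

Section \ref{model} defines the model and the algorithms. Section \ref{transcripts} studies transcripts, and Section \ref{signals} gives the consequences for the number of factors. Section \ref{concl} concludes. The main technical lemma is proved in the appendix.

\section{High Dimensional Factor Model with Limited Memory}\label{model}

We observe
\begin{equation}\label{fm}
y_t=\sum_{k=1}^K\sqrt{\theta_k/p}\;\Psi^{1/2}u_k\,f_{kt}+\epsilon_t\in\R^p,\qquad t\in[n]=\{1,\dots,n\},
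\end{equation}
under the following conditions.
\begin{itemize}
\item {\bf Condition C1:} The entries of the loading vectors $u_k\in\R^p$ are i.i.d.\ from a fixed law, and the factors $f_{kt}$ are i.i.d.\ from a fixed law. Both laws have mean $0$, variance $1$ and moment generating function at most $t\mapsto e^{Mt^2/2}$, for some $M\ge1$.
\item {\bf Condition C2:} The errors $\epsilon_t$ are i.i.d.\ $N(0,\Psi)$, where $\Psi$ is diagonal with entries in $[1/C_0,C_0]$ for a constant $C_0>1$. Loadings, factors and errors are independent.
\item {\bf Condition C3:} $p/n\to\rho\in(0,\infty)$, while $K$ and $\theta_1\ge\dots\ge\theta_K>0$ are fixed.
\end{itemize}
Condition C1 covers Gaussian loadings, sparse loadings with any fixed fraction of nonzero entries, and Gaussian or discrete factors. Let $\bR$ be the correlation matrix of $y_t$ given the loadings. Since $u_j^\top u_k/p\to1(j=k)$ and $\|u_k\|_\infty^2/p\to0$ in probability, we have $\lambda_k(\bR)\to1+\theta_k$ for $k\le K$, and the other eigenvalues tend to $1$. Thus $K^*=\#\{k:\theta_k>\sqrt\rho\}$.

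{\bf Definition of Streaming Algorithms:} An algorithm with $T$ passes and $s\ge1$ bits reads $y_1,\dots,y_n$ in order, $T$ times, and keeps a state in $\{0,1\}^s$. Each new state is an arbitrary measurable function of the old state, the current observation, the time and an independent random seed. The output is a function of the last state and the seed. Running time is not restricted.

{\bf Definition of Protocols:} The columns of a $p\times n$ matrix $Y$ are split into blocks $Y_1,\dots,Y_m$ with $n_i$ columns, where $m$ is fixed and $n_i/n\to1/m$. Machine $i$ holds $Y_i$. The machines write $N$ bits on a common board. The bits already written determine who writes next, and each bit is a measurable function of the board and the writer's block. The final board $\Pi$ is the transcript.

Each event $\{\Pi=t\}$ is a product set $A_1^t\times\dots\times A_m^t$. This is the only property of protocols that we use. For a fixed seed, a streaming algorithm gives a protocol with $N=mTs$: each machine writes the state when it finishes its block (Alon, Matias and Szegedy, 1999).

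We write $\gamma=n/p$ and $\gamma_i=n_i/p$. For $b\in\R^n$, $b^{(i)}$ is its $i$th block. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_F$ the Frobenius inner product and norm.

\section{Properties of transcripts under factor model}\label{transcripts}

This section treats one factor. Let $\mu=\mu_u\otimes\mu_f$ be the law of $(u,f)\in\R^p\times\R^n$, let $H=uf^\top/\sqrt p$, and let $W$ be an independent $p\times n$ standard Gaussian matrix. Define three laws:
$$
\PP_0:\ Y=W,\qquad \PP_\theta:\ Y=\sqrt\theta H+W,\qquad \PP^*_\theta:\ Y=\sqrt{1+\theta/p}\;W .
$$
The law $\PP^*_\theta$ has no factor and the same marginal variances as $\PP_\theta$. We write $\|\cdot\|_2$ for the norm of $L^2(\PP_0)$.

\subsection{Reduction to the low-degree likelihood ratio}

For complex $z$ put
$$
L(z;u,f)=\exp\{z\langle H,Y\rangle-z^2\|H\|_F^2/2\}=\sum_{d\ge0}z^dL_d(u,f).
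$$
Here $L_d$ is a Hermite polynomial of degree $d$ in $Y$, and
\begin{equation}\label{orth}
\E_0[L_d(u,f)L_{d'}(u',f')]=1(d=d')\,\langle H,H'\rangle^d/d!.
\end{equation}
For $x\ge0$, $L(x)=\int L(x;u,f)\,d\mu$ is the likelihood ratio $d\PP_{x^2}/d\PP_0$. Its low-degree part is $L^{\le D}(z)=\sum_{d\le D}z^d\int L_d\,d\mu$. The first lemma is a version of the standard low-degree bound (Kunisky, Wein and Bandeira, 2019).

\begin{lem}\label{ld}
Let $x_1^4<\rho$ and let $H,H'$ be independent. There are $\kappa_0>0$ and $c_0<1$ such that $x_1^{2d}\,\E|\langle H,H'\rangle|^d/d!\le4c_0^d$ for all $d\le\kappa_0p$ and all large $n$.
\end{lem}
{\bf Proof.} Given $\eta>0$, we have $\E e^{t\,u^\top u'}\le e^{(1+\eta)pt^2/2}$ for small $|t|$. Use $|w|^d\le\{d/(et)\}^d(e^{tw}+e^{-tw})$ with $t=\sqrt{d/p}$. For small $\kappa_0$ this gives $\E|u^\top u'|^d\le2(e^{\eta-1}dp)^{d/2}$, and likewise for $f$ with $n$ in place of $p$. Since $\langle H,H'\rangle=(u^\top u')(f^\top f')/p$ and $d!\ge(d/e)^d$, the quantity in the lemma is at most $4(e^\eta x_1^2\sqrt\gamma)^d$. Take $\eta$ small. \qed

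\begin{thm}\label{lowdeg}
Let $x_0^4<\rho$. There are $\kappa_0>0$ and $m_0$, depending only on $x_0$, $\rho$ and the laws in Condition C1, with the following property. For $m\ge m_0$, $D=\lfloor\kappa_0p\rfloor$ and any sequence of protocols with $N=o(p^2)$,
$$
\sup_{0\le x\le x_0}\E_0\Big|\E_0\big[L(x)-L^{\le D}(x)\,\big|\,\Pi\big]\Big|\to0 .
$$
\end{thm}

The difference in the theorem is exponentially small when $x$ is near $0$. We will show that, after a truncation, it has an arbitrarily small exponential growth rate on a fixed complex neighborhood of $[0,x_0]$. Analyticity then carries the smallness from $0$ to $x_0$.

Let $\mu^\circ$ be the restriction of $\mu$, without normalization, to
$$
\mathcal B=\big\{(u,f):\ \big|\|u\|^2-p\big|\le p^{3/4},\ \ \big|\|f^{(i)}\|^2-n_i\big|\le p^{3/4}\ \text{for all } i\big\}.
$$
Then $\mu(\mathcal B)\to1$, and $\|H\|_F^2\le2n$ on $\mathcal B$ for large $n$. The growth bound comes from the next lemma, proved in the appendix.

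\begin{lem}\label{main}
Let $x_1>0$, $x_1^4<\rho$ and $R_0=x_1+1$. There are $\alpha>1$, $r\in(0,1)$ and $\tau>0$, depending only on $x_1$, $\rho$ and the laws in Condition C1, such that for every $\xi>0$ the following holds once $m\ge m_0(\xi)$.

For any sequence of protocols with $N=o(p^2)$ there are a statistic $\Pi^+$ that determines $\Pi$, a set $\mathcal G$ with $\PP_0(\Pi^+\in\mathcal G)\to1$, and sets $B_\pi\subset\R^p\times\R^n$. For large $n$ and all $\pi\in\mathcal G$, the function $Z_\pi(z;u,f)=\E_0[L(z;u,f)\,|\,\Pi^+=\pi]$ is entire in $z$, and
\begin{align}
\mu^\circ(B_\pi^c)&\le e^{-\tau p},\label{m1}\\
\int_{B_\pi}Z_\pi(x;u,f)^\alpha\,d\mu^\circ&\le e^{\xi p}\qquad(0\le x\le x_1),\label{m2}\\
\int_{B_\pi}|Z_\pi(z;u,f)|^r\,d\mu^\circ&\le e^{\xi p}\qquad(|z|\le R_0).\label{m3}
\end{align}
\end{lem}
The threshold $x_1^4<\rho$ is needed for \eqref{m2}, and the large number of machines for \eqref{m3}. It is essential that $\alpha,r,\tau$ do not depend on $\xi$ or $m$.

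\medskip
{\bf Proof of Theorem \ref{lowdeg}.} Fix $x_1>x_0$ with $x_1^4<\rho$, and take $\kappa_0$ from Lemma \ref{ld}. We apply Lemma \ref{main} with a value of $\xi$ chosen in Step 2.

{\it Step 1: growth near the real segment.} Let $\omega_z$ be harmonic measure from $z$ in the slit disc $\{|z|<R_0\}\setminus[0,x_1]$. The mass it gives to the circle tends to $0$ uniformly as $z$ approaches the slit. Choose $d_0<x_1-x_0$ so that this mass is at most $r(1-1/\alpha)$ on
$$
\mathcal N=\{z:{\rm dist}(z,[0,x_0])<d_0\}.
$$
For $z$ on the slit, take $\omega_z$ to be the point mass at $z$. Put $q=\alpha$ on the slit and $q=r$ on the circle. For $z\in\mathcal N$, the measure $\omega_z/q$ has mass at most $1$. Subharmonicity of $\log|Z_\pi|$ and Jensen's inequality give
$$
|Z_\pi(z)|\le\exp\int\log\big(|Z_\pi(w)|^{q(w)}\big)\frac{\omega_z(dw)}{q(w)}\le1+\int|Z_\pi(w)|^{q(w)}\frac{\omega_z(dw)}{q(w)} .
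$$
By \eqref{m2} and \eqref{m3}, $F_\pi(z)=\int_{B_\pi}Z_\pi(z)\,d\mu^\circ$ satisfies $|F_\pi(z)|\le1+e^{\xi p}$ on $\mathcal N$.

{\it Step 2: continuation.} Define $L_\circ^{\le D}$ like $L^{\le D}$, with $\mu^\circ$ in place of $\mu$. For a measurable $\varphi$ with $|\varphi|\le1_{\mathcal G}$ put
$$
G(z)=\E_0\big[\varphi(\Pi^+)\{F_{\Pi^+}(z)-L_\circ^{\le D}(z)\}\big].
$$
On $\mathcal B$ we have $\|L(z;u,f)\|_2^2\le e^{2n|z|^2}$, so $G$ is entire. By Step 1, \eqref{orth} and Lemma \ref{ld}, $|G|\le e^{2\xi p}$ on $\mathcal N$ for large $n$.

Next compare both terms of $G$ with $\int L(z;u,f)\,d\mu^\circ$. For the first, use \eqref{m1} and the Cauchy--Schwarz inequality under $\PP_0\otimes\mu^\circ$. For the second, use \eqref{orth} and $\sum_{d>D}y^d/d!\le e^{-D+ey}$. This yields
$$
|G(z)|\le e^{-\tau p/2+n|z|^2}+e^{-D/2+en|z|^2}.
$$
So $|G|\le e^{-\tau_1p}$ on a disc $|z|\le d_1<d_0$, where $\tau_1=\min(\tau,\kappa_0)/4$. Apply the maximum principle to $\log|G|$ on $\mathcal N$ with this disc removed. It gives
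$$
\sup_{0\le x\le x_0}|G(x)|\le\exp(-\omega_1\tau_1p+2\xi p).
$$
Here $\omega_1\in(0,1]$ is a lower bound for the harmonic measure of the circle $|z|=d_1$ from the points of $(d_1,x_0]$. Neither $\omega_1$ nor $\tau_1$ depends on $\xi$ or $m$. Take $\xi=\omega_1\tau_1/3$, which fixes $m_0$. Since $\varphi$ is arbitrary,
\begin{equation}\label{close}
\sup_{0\le x\le x_0}\E_0\Big[1_{\mathcal G}(\Pi^+)\,\big|F_{\Pi^+}(x)-\E_0[L_\circ^{\le D}(x)\,|\,\Pi^+]\big|\Big]\to0 .
\end{equation}

{\it Step 3: removing the truncation.} By \eqref{orth},
$$
\|L^{\le D}(x)-L_\circ^{\le D}(x)\|_2^2\le\sum_{d\le D}x_0^{2d}\,\E\big[1_{\mathcal B^c}(u,f)\,|\langle H,H'\rangle|^d\big]/d! .
$$
Each term tends to $0$ and Lemma \ref{ld} dominates the sum. Hence \eqref{close} also holds with $L^{\le D}$.

Let $\Delta=\E_0[L^{\le D}(x)-L(x)\,|\,\Pi^+]$. For real $x$, $\E_0[L(x)\,|\,\Pi^+]$ is nonnegative, and on $\mathcal G$ it is at least $F_{\Pi^+}(x)$. Therefore
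$$
\E_0\Delta_+\le o(1)+\PP_0(\Pi^+\notin\mathcal G)^{1/2}\|L^{\le D}(x)\|_2\to0 .
$$
Since $\E_0\Delta=0$, we get $\E_0|\Delta|=2\E_0\Delta_+\to0$, uniformly in $x$. Conditioning on $\Pi$ finishes the proof. \qed

\subsection{Total variation between transcripts}

Theorem \ref{lowdeg} and Lemma \ref{ld} already exclude consistent tests. The next theorem shows that the machines learn almost nothing about the low-degree part either, apart from the total variance.

\begin{thm}\label{tv}
Let $\theta_n\to\theta<\sqrt\rho$. There is a constant $C$, depending only on $\theta$, $\rho$ and the laws in Condition C1, such that for every $m$ and any sequence of protocols with $N=o(p^2)$,
$$
\limsup_{n\to\infty}\ \sup_E\big|\PP_{\theta_n}(\Pi\in E)-\PP^*_{\theta_n}(\Pi\in E)\big|\le C/\sqrt m .
$$
The same holds for randomized protocols when the seed is included in $\Pi$.
\end{thm}
{\bf Proof.} A bound for every sequence of deterministic protocols is uniform over them. So the last statement follows by conditioning on the seed. Enlarging $C$, we may assume $m\ge m_0$. Let $L^*=d\PP^*_{\theta_n}/d\PP_0$ and $L^{\le D}=L^{\le D}(\sqrt{\theta_n})$. By Theorem \ref{lowdeg}, it suffices to bound $\E_0|\E_0[L^{\le D}-L^*\,|\,\Pi]|$.

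{\it Step 1: reduction to a multilinear form.} Let $S_i=Y_iY_i^\top-n_i\bI_p$. For symmetric $A$, ${\rm Var}_0\langle A,S_i\rangle=2n_i\|A\|_F^2$. Project $L^{\le D}$ and $L^*$ orthogonally onto the polynomials of Hermite degree $0$ or $2$ in each block. For $D\ge2m$ the projections are
$$
\tilde L=\E_u\prod_{i=1}^m\Big(1+\frac{\theta_n}{2p}u^\top S_iu\Big),\qquad
\tilde L^*=\prod_{i=1}^m\Big(1+\frac{\theta_n}{2p}\tr S_i\Big).
$$
Let $\lambda=\theta^2/\rho<1$ and $g\sim N(0,1)$. The moments of $u^\top u'/\sqrt p$ and $f^\top f'/\sqrt n$ converge to those of $g$. With \eqref{orth} and Lemma \ref{ld} this gives
\begin{align*}
\|L^{\le D}\|_2^2&\to\E e^{\lambda g^2/2},&
\|\tilde L\|_2^2&=\E\prod_i\Big(1+\frac{\theta_n^2n_i(u^\top u')^2}{2p^2}\Big)\to\E\Big(1+\frac{\lambda g^2}{2m}\Big)^m,\\
\|L^*\|_2^2&\to e^{\lambda/2},&
\|\tilde L^*\|_2^2&=\prod_i\Big(1+\frac{\theta_n^2n_i}{2p}\Big)\to\Big(1+\frac\lambda{2m}\Big)^m .
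\end{align*}
For $y\ge0$ we have $e^y-(1+y/m)^m\le y^2e^y/(2m)$. By Pythagoras' theorem, both $\|L^{\le D}-\tilde L\|_2$ and $\|L^*-\tilde L^*\|_2$ are at most $C/\sqrt m+o(1)$.

Put $\Xi=uu^\top-\bI_p$ and $\Lambda_J=\E_u\prod_{i\in J}\{\theta_n\langle S_i,\Xi\rangle/(2p)\}$. Then
$$
\tilde L-\tilde L^*=\sum_{\emptyset\ne J\subset[m]}\Lambda_J\prod_{i\notin J}\Big(1+\frac{\theta_n}{2p}\tr S_i\Big).
$$
Under $\PP_0$ the blocks are independent given $\Pi$, and the last product is bounded in $L^2$. It remains to show that $\|\E_0[\Lambda_J\,|\,\Pi]\|_2\to0$ for each $J$.

{\it Step 2: the transcript leaves the variance of $\Lambda_J$ intact.} This step follows the idea behind the lower bounds for the gap-Hamming problem (Chakrabarti and Regev, 2012; Vidick, 2012). Let $k=|J|$ and $\hat S_i=S_i/\sqrt{2n_i}$, an isotropic vector in the space of symmetric matrices. Then
$$
\Lambda_J=c_J\big\langle\mathcal T,\textstyle\bigotimes_{i\in J}\hat S_i\big\rangle,\qquad\mathcal T=\E\,\Xi^{\otimes k},\qquad c_J^2=O(p^{-k}),
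$$
and $\E_0\Lambda_J^2=c_J^2\|\mathcal T\|_F^2$.

Let $C_i={\rm Cov}_0(\hat S_i\,|\,\Pi)$ and $D_i=(\bI-C_i)_+$. Expanding each $\hat S_i$ about its conditional mean splits $\Lambda_J$ into conditionally orthogonal terms. Keeping only the fully centered term gives ${\rm Var}_0(\Lambda_J\,|\,\Pi)\ge c_J^2\langle\mathcal T,(\bigotimes_iC_i)\mathcal T\rangle$. Also $\bigotimes_iC_i\succeq\bigotimes_i(\bI-D_i)\succeq\bI-\sum_iD_i$, where $D_i$ acts on the $i$th tensor factor. Hence, with an independent copy $\Xi'$ of $\Xi$,
$$
\|\E_0[\Lambda_J\,|\,\Pi]\|_2^2\le c_J^2\sum_{i\in J}\E_0\E_{u,u'}\big[\langle\Xi,D_i\Xi'\rangle\langle\Xi,\Xi'\rangle^{k-1}\big].
$$
The vector $\Xi$ is centered and has a bounded covariance operator, so $\E_{u,u'}\langle\Xi,D_i\Xi'\rangle^2=O(\|D_i\|_F^2)$. Moreover $\langle\Xi,\Xi'\rangle=(u^\top u')^2-\|u\|^2-\|u'\|^2+p$ is $O(p)$ in every $L^q$. By the Cauchy--Schwarz inequality,
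\begin{equation}\label{Dbound}
\|\E_0[\Lambda_J\,|\,\Pi]\|_2^2\le O(p^{-1})\sum_{i\in J}\E_0\|D_i\|_F .
\end{equation}

Talagrand's (1996) inequality says that a law with relative entropy $h$ from the standard Gaussian law can be coupled to it with mean squared distance at most $2h$. Given $\Pi=t$, the relative entropy of $Y_i$ is at most $-\log\PP_0(\Pi=t)$, whose average is at most $N$. So there is a standard Gaussian $Y_i'$, independent of $\Pi$, with $\E\|Y_i-Y_i'\|_F^2\le2N$. The corresponding $\hat S_i'$ satisfies
$$
\|\hat S_i-\hat S_i'\|_F\le(\|Y_i\|+\|Y_i'\|)\,\|Y_i-Y_i'\|_F/\sqrt{2n_i}.
$$
Both $Y_i$ and $Y_i'$ are unconditionally standard Gaussian, so their operator norms are $O(\sqrt p)$ outside an exponentially small event. Thus $\E\|\hat S_i-\hat S_i'\|_F^2=O(mN)+o(1)=o(p^2)$.

Finally, let $\lambda_j$ be the eigenvalues of $C_i$. Compare the conditional standard deviations of $\hat S_i$ and $\hat S_i'$ along each eigenvector to get
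$$
\|D_i\|_F^2\le4\sum_j\big(1-\sqrt{\lambda_j}\big)^2\le4\,\E\big[\|\hat S_i-\hat S_i'\|_F^2\,\big|\,\Pi\big].
$$
Hence $\E_0\|D_i\|_F=o(p)$, and \eqref{Dbound} tends to $0$. \qed

\section{Minimum signals and optimal threshold}\label{signals}

\subsection{Minimal signal strength}

\begin{thm}\label{invisible}
Assume Conditions C1--C3, and suppose that $\theta_{K_0+1},\dots,\theta_K<\sqrt\rho$ for some $K_0<K$. Consider model \eqref{fm} and the reduced model that keeps only its first $K_0$ factor terms and has error covariance
$$
\Big(1+p^{-1}\sum_{k>K_0}\theta_k\Big)\Psi .
$$
For any sequence of streaming algorithms with $Ts=o(p^2)$, the total variation distance between the laws of the output under the two models tends to $0$. The algorithms may depend on $\Psi$, the strengths and the laws in Condition C1.
\end{thm}
{\bf Proof.} For $K_0\le k\le K$, let $\mathcal M_k$ keep the first $k$ factor terms and have error covariance $\sigma_k^2\Psi$, where $\sigma_k^2=1+p^{-1}\sum_{j>k}\theta_j$. Fix $k>K_0$, and let $A$ be the $p\times n$ matrix contributed by the first $k-1$ factors. The data matrix is $A+\sigma_k\Psi^{1/2}Y$ with $Y$ independent of $A$. Here $Y\sim\PP_{\theta_k/\sigma_k^2}$ under $\mathcal M_k$, and $Y\sim\PP^*_{\theta_k/\sigma_k^2}$ under $\mathcal M_{k-1}$.

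Regard $A$ as part of the seed. For every fixed $m$, the algorithm is then a randomized protocol on $Y$ with $N=mTs=o(p^2)$. By Theorem \ref{tv}, the output laws under $\mathcal M_k$ and $\mathcal M_{k-1}$ are within $C/\sqrt m+o(1)$. Let $m\to\infty$ and sum over $k$. \qed

\begin{rem}\rm
The proof uses nothing about the retained factors except their independence from the rest. They may be strong, serially dependent or growing in number. The matrix $\Psi$ may be any positive definite matrix. The algorithm may also read consecutive batches of $o(n)$ observations at a time at no cost in memory.
\end{rem}

Fix the two laws in Condition C1 and an integer $r_{\max}\ge1$. Let $\mathcal F(v_0)$ be the class of models \eqref{fm} with $0\le K\le r_{\max}$ and $1+\theta_k>v_0$ for all $k\le K$.

\begin{cor}\label{guess}
If $v_0<1+\sqrt\rho$, every estimator $\hat K$ with $Ts=o(p^2)$ satisfies
$$
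\limsup_{n\to\infty}\ \inf_{\mathcal F(v_0)}\PP(\hat K=K)\le\frac1{r_{\max}+1}.
$$
A uniform random guess attains this bound.
\end{cor}
{\bf Proof.} Choose $\theta\in(0,\sqrt\rho)$ with $1+\theta>v_0$. For $K=0,\dots,r_{\max}$, take all strengths equal to $\theta$ and $\Psi=(1+K\theta/p)^{-1}\bI_p$. By Theorem \ref{invisible}, in each of these models $\hat K$ has asymptotically the same law as under $\PP_0$. So the $r_{\max}+1$ success probabilities sum to at most $1+o(1)$. \qed

\subsection{Optimal threshold and optimal memory}

Let $\hat\bR$ be the correlation matrix obtained from $n^{-1}\sum_ty_ty_t^\top$. Put $\phi(\theta)=(1+\theta)(1+\rho/\theta)$, which increases on $[\sqrt\rho,\infty)$.

{\bf Summary of Method:} Fix a margin $\varepsilon>0$ and let $t_0=\{\phi(\sqrt\rho)+\phi(\sqrt\rho+\varepsilon)\}/2$. Compute the $p$ sample variances in one pass. Draw a $p\times r_{\max}$ standard Gaussian matrix $G$. Compute $(\hat\bR/t_0)^TG$ with $T=\lceil C\log p\rceil$, using one pass for each multiplication. Let $\hat K$ be the number of its singular values above $1$.

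This is correlation thresholding carried out by the classical block power method.

\begin{thm}\label{upper}
Assume Conditions C1--C3 with $K\le r_{\max}$ and $\theta_1\le C_0$, and suppose that no $\theta_k$ lies in $(\sqrt\rho,\sqrt\rho+\varepsilon)$. If $C$ is large enough, $\PP(\hat K=K^*)\to1$. The method uses $O(\log p)$ passes and $O(p\log p)$ bits, and does not need to know $\Psi$ or the laws in Condition C1.
\end{thm}
{\bf Proof.} We use the following result (Benaych-Georges and Nadakuditi, 2012, Section 3.1). Let $A$ be independent of $W$, of fixed rank, with squared singular values converging to $\theta_k$, where $\theta_k=0$ beyond the rank. Then for fixed $k$, the $k$th squared singular value of $A+W/\sqrt n$ converges to $\phi(\max\{\theta_k,\sqrt\rho\})$.

The sample variances divided by the entries of $\Psi$ tend to $1$ uniformly, so $\lambda_k(\hat\bR)$ has the same limit. Thus, for some $c>0$ and with probability tending to one, $\hat\bR/t_0$ has $K^*$ eigenvalues above $1+c$ and the rest below $1-c$. Let $V$ contain the top $K^*$ eigenvectors. The $K^*$th singular value of $(\hat\bR/t_0)^TG$ is at least $(1+c)^T$ times that of $V^\top G$, a standard Gaussian matrix of fixed size. The next one is at most $(1-c)^T\|G\|$. These bounds tend to $\infty$ and $0$.

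With probability tending to one, all stored numbers are at most $p^{O(1)}$, and rounding errors grow by a factor of at most $p^{O(1)}$. So $O(\log p)$ bits for each of $O(p)$ numbers suffice. \qed

The condition $Ts=o(p^2)$ in Theorem \ref{invisible} cannot be relaxed to $O(p^2)$. This is shown by the known exhaustive search test, applied to rounded data.

\begin{thm}\label{quadratic}
Let $\theta>0$. Let the loadings equal $\pm\varepsilon^{-1/2}$ with probability $\varepsilon/2$ each, and $0$ otherwise. If $\varepsilon$ is small enough, a one-pass algorithm with $O(p^2)$ bits distinguishes $\PP_\theta$ from $\PP^*_\theta$ with error probabilities tending to $0$.
\end{thm}
{\bf Proof.} Let $\mathcal S$ consist of the normalized vectors in $\{0,\pm1\}^p$ with between $1$ and $2\varepsilon p$ nonzero entries. Then $|\mathcal S|\le e^{hp}$, where $h\to0$ as $\varepsilon\to0$. Consider $\max_{v\in\mathcal S}\|Y^\top v\|/\sqrt n$. Under $\PP^*_\theta$ it is at most $1+\sqrt{2h\rho}+o_P(1)$, by Gaussian concentration and a union bound. Under $\PP_\theta$ the choice $v=u/\|u\|$ shows that it is at least $\sqrt{1+\theta}-o_P(1)$. These bounds are separated for small $\varepsilon$.

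Round each entry of $Y$ to $\eta\mathbb Z$ at random and without bias. Given $Y$, the errors are independent, centered and bounded by $\eta$. Their operator norm is $O(\eta\sqrt n)$ with probability tending to one, so the separation persists for small $\eta$. The rounded matrix takes $\sum_{j,t}O(1+|Y_{jt}|/\eta)$ bits, which is $O(p^2)$ with probability tending to one. \qed

\section{Conclusions}\label{concl}

The level $1+\sqrt\rho$ used by eigenvalue thresholding is the exact minimal signal strength for all algorithms with $Ts=o(p^2)$. For them, a fixed degree of sparsity in the loadings or non-Gaussianity of the factors does not lower it, although sparsity lowers the statistical threshold. The result limits memory and passes. It does not settle the corresponding conjecture about polynomial running time. The critical strength $\theta=\sqrt\rho$, non-Gaussian errors and loadings with a vanishing fraction of nonzero entries are not covered.

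\appendix
\section*{Appendix: Proof of Lemma \ref{main}}

Throughout, $X=Y/\sqrt p$, the number $m$ is fixed, and $\delta>0$ is a constant chosen last. Appendix \ref{A} refines the transcript so that each block is known on subspaces of dimension $o(p)$ and is close to Gaussian elsewhere. Appendices \ref{B} and \ref{C} control the known part, and Appendix \ref{D} the unknown part. Appendix \ref{E} combines them.

\section{Refining the transcript}\label{A}

The construction is a Gaussian version of the density-restoring partition of G\"o\"os, Pitassi and Watson (2017).

A {\it query} to block $i$ is a vector $a\in\mathbb Q^p$ or $b\in\mathbb Q^{n_i}$. Its {\it answer} is $Y_i^\top a$ or $Y_ib$. For a finite list $\sigma$ of queries, let $\mathcal A_\sigma$ be the $\sigma$-field of the answers. Let $U_i\subset\R^p$ and $V_i\subset\R^{n_i}$ be the spans of the queries, with projections $P_i$ and $Q_i$. The answers determine $Y_i-P_i^\perp Y_iQ_i^\perp$. For a fixed list, under $\PP_0$, they are independent of $P_i^\perp Y_iQ_i^\perp$.

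\begin{lem}\label{refine}
There is a statistic $\Pi^+$ which determines $\Pi$ and, outside a failure event of $\PP_0$-probability at most $me^{-p}$, consists of $\Pi$, lists $\sigma_1,\dots,\sigma_m$ of length at most $(N+p)/(\delta p)$, and their answers.

For such a value $\pi$, let $\PP_\pi$ be the $\PP_0$-law of $Y$ given $\Pi^+=\pi$. Let $\PP_\pi^G$ be the Gaussian law of $Y$ given only the answers, with the lists treated as fixed. For almost every $\pi$, the blocks are independent under $\PP_\pi$, the density $d\PP_\pi/d\PP^G_\pi$ is bounded, and
\begin{equation}\label{dense}
\PP_\pi(E)\le e^{\delta kp}\,\PP_\pi^G(E)
\end{equation}
for every event $E$ determined by the answers to $k\ge1$ further fixed queries to one block.
\end{lem}
{\bf Proof.} Put $\varepsilon_l=e^{-N-p+\delta lp}$. Fix a transcript $t$ and a machine $i$, and start with $A=A_i^t$. Go through the countably many lists of length at most $(N+p)/(\delta p)$. Take longer lists first, use a fixed enumeration within each length, and end with the empty list. At a list $\sigma$ of length $l$, define
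$$
A_\sigma=A\cap\{\PP_0(A\,|\,\mathcal A_\sigma)>\varepsilon_l\},
$$
and remove $A_\sigma$ from $A$. If $Y_i\in A_\sigma$, set $\sigma_i=\sigma$. If $Y_i$ is never removed, declare failure.

After the step at $\sigma$ we have $\PP_0(A\,|\,\mathcal A_\sigma)\le\varepsilon_l$ almost surely, and this persists because $A$ only shrinks. The final set $A$ has probability at most $\varepsilon_0$. So failure has probability at most $m2^N\varepsilon_0\le me^{-p}$.

Let $\sigma'$ extend $\sigma$ by $k$ queries. Either $\sigma'$ was treated earlier or $\varepsilon_{l+k}\ge1$. In both cases $\PP_0(A_\sigma\,|\,\mathcal A_{\sigma'})\le\varepsilon_{l+k}$. On $A_\sigma$ we have $\PP_0(A_\sigma\,|\,\mathcal A_\sigma)>\varepsilon_l$. The law $\PP_\pi$ is a product over blocks, and block $i$ has density $1_{A_\sigma}/\PP_0(A_\sigma\,|\,\mathcal A_\sigma)$ with respect to $\PP^G_\pi$. Its density on $\mathcal A_{\sigma'}$ is therefore at most $\varepsilon_{l+k}/\varepsilon_l=e^{\delta kp}$. There are only countably many $\sigma'$, so one null set serves for all. \qed

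We need two consequences.

(a) If $E$ is determined by $k$ further queries to each block, chosen adaptively from earlier answers, then $\PP_\pi(E)\le e^{m\delta kp}\PP_\pi^G(E)$. To see this, split $E$ according to the countably many possible query sequences. Each part is determined by fixed queries, so \eqref{dense} and independence apply to it.

(b) For any real $b$ with $Q_i^\perp b\ne0$, the $\PP_\pi$-law of $P_i^\perp Y_iQ_i^\perp b/\|Q_i^\perp b\|$ has density at most $e^{\delta p}$ with respect to the standard Gaussian law on $U_i^\perp$. This is \eqref{dense} for rational $b$, and the bound passes to weak limits.

\section{A uniform inequality for Gaussian matrices}\label{B}

For a vector $a$ and a set $I$ of its coordinates put
$$
q_I(a)=\tfrac12\|a_{I^c}\|^2+\tfrac1{2M}\|a_I\|^2 .
$$
Up to a factor close to one, this will bound from below the entropy cost of moving the mean of $u$ to $a$. The cost is discounted on a small set $I$ of large coordinates, which is where sparse laws differ from the Gaussian law. The next lemma shows that the discount does not move the threshold. It is related to the local convexity of the TAP free energy, for which Celentano (2024) also uses the Sudakov--Fernique inequality.

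\begin{lem}\label{tap}
There are $c_1\in(0,1/(2M))$ and $\beta>0$, depending only on $x_1,\rho,M$, such that the following event $\mathcal E$ has $\PP_0(\mathcal E)\to1$. We have $\|X\|\le2+\sqrt\gamma$, and for all $x\in[0,x_1]$, $a\in\R^p$, $b\in\R^n$, $I\subset[p]$ and $J\subset[n]$ with $|I|,|J|\le\beta p$,
$$
x\,a^\top Xb-\frac{x^2}2(\gamma\|a\|^2+\|b\|^2)\le q_I(a)+q_J(b)-c_1(\|a\|^2+\|b\|^2).
$$
\end{lem}
{\bf Proof.} The norm bound is standard. Fix $I,J$, and let $\Theta$ be the supremum over unit vectors $a,b$ of $a^\top Yb-\sqrt p\|a_{I^c}\|-\sqrt n\|b_{J^c}\|$. The Sudakov--Fernique inequality says that, between two Gaussian processes with the same mean function, the one with larger increment variances has the larger expected supremum. For unit vectors, $\|ab^\top-a'b'^\top\|_F^2\le\|a-a'\|^2+\|b-b'\|^2$. So we may replace $a^\top Yb$ by $g^\top a+g'^\top b$, with independent standard Gaussian $g,g'$. Hence
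$$
\E\Theta\le\E(\|g\|-\sqrt p)_++\E\|g_I\|+\E(\|g'\|-\sqrt n)_++\E\|g'_J\|\le O(1)+2\sqrt{\beta p}.
$$
The function $\Theta$ is $1$-Lipschitz in $Y$. Given $\eta>0$ and small $\beta$, concentration gives $\PP_0(\Theta>\eta\sqrt p)\le e^{-\eta^2p/8}$ for large $n$, while there are at most $e^{\eta^2p/16}$ pairs $(I,J)$. So with probability tending to one, for all $a,b,I,J$,
$$
a^\top Xb\le\|a_{I^c}\|\|b\|+\sqrt\gamma\|a\|\|b_{J^c}\|+\eta\|a\|\|b\| .
$$
On this event, $q_I(a)+q_J(b)+\frac{x^2}2(\gamma\|a\|^2+\|b\|^2)-x\,a^\top Xb$ is at least
$$
\tfrac12(\|a_{I^c}\|-x\|b\|)^2+\tfrac12(\|b_{J^c}\|-x\sqrt\gamma\|a\|)^2+\tfrac1{2M}(\|a_I\|^2+\|b_J\|^2)-x\eta\|a\|\|b\| .
$$
The first three terms vanish together only if $\|a\|=x\|b\|$ and $\|b\|=x\sqrt\gamma\|a\|$. This forces $a=b=0$, because $x^2\sqrt\gamma$ stays below $1$. Their sum is continuous in $(x,\gamma)$ and is continuous and homogeneous of degree two in $(\|a_I\|,\|a_{I^c}\|,\|b_J\|,\|b_{J^c}\|)$. By compactness it is at least $2c_1(\|a\|^2+\|b\|^2)$ for some $c_1>0$ not depending on $\eta$. Take $\eta=c_1/x_1$. \qed

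Let $\mathcal G$ be the set of values $\pi$ that satisfy the conclusions of Lemma \ref{refine} and have $\PP_\pi(\mathcal E)\ge1/2$. By Markov's inequality, $\PP_0(\Pi^+\in\mathcal G)\to1$.

\section{The known part of the data}\label{C}

For $\pi\in\mathcal G$, let $X^\perp$ have blocks $P_i^\perp X_iQ_i^\perp$. Then $\bar X=X-X^\perp$ is a function of $\pi$ and has rank $o(p)$. Put
$$
\Gamma(a,b)=\sum_{i=1}^m\big(\gamma_i\|P_ia\|^2+\|Q_ib^{(i)}\|^2\big).
$$

\begin{lem}\label{known}
For every $m$ and $\xi'>0$ there is $\delta_0>0$ such that the following holds for each $\delta\le\delta_0$, all large $n$ and all $\pi\in\mathcal G$. We have $\|\bar X\|\le3+\sqrt\gamma$. For $x,I,J$ as in Lemma \ref{tap} and $\|a\|^2+\|b\|^2\le p$,
\begin{equation}\label{knowneq}
x\,a^\top\bar Xb-\frac{x^2}2\Gamma(a,b)\le q_I(a)+q_J(b)-c_1(\|a\|^2+\|b\|^2)+\xi'p .
\end{equation}
\end{lem}
{\bf Proof.} Fix $\pi,x,I,J,a,b$. By continuity we may take $a,b$ rational. Write $q_I(a)-c_1\|a\|^2=a^\top Aa/2$ and $q_J(b)-c_1\|b\|^2=b^\top A'b/2$, where $0\preceq A,A'\preceq\bI$. On $\mathcal E$ the function
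$$
\mathcal H(a,b)=x\,a^\top Xb-\frac{x^2}2(\gamma\|a\|^2+\|b\|^2)-\tfrac12a^\top Aa-\tfrac12b^\top A'b
$$
is nonpositive everywhere. We use further queries to turn $(a,b)$ into a pair at which this fact implies \eqref{knowneq}. The iteration is a linear message passing scheme, analyzed by the conditioning method of Bolthausen (2014).

{\it Step 1: the iteration.} Start from $(a_0,b_0)=(a,b)$. At stage $k$, let $U_i^k$ be spanned by $U_i$ and $a_0,\dots,a_{k-1}$. Let $V_i^k$ be spanned by $V_i$ and $b_0^{(i)},\dots,b_{k-1}^{(i)}$. Define $P_{i,k}$, $Q_{i,k}$, $X_k^\perp$ and $\bar X_k$ from these subspaces, and set
$$
v_k=xX_k^\perp b_k,\quad w_k=x(X_k^\perp)^\top a_k,\quad
e_k=\sum_i\gamma_i\|P_{i,k}^\perp a_k\|^2,\quad e_k'=\sum_i\|Q_{i,k}^\perp b_k^{(i)}\|^2 .
$$
Querying $a_k$ and $b_k^{(i)}$ in each block reveals $v_k$ and $w_k$. Let $a_{k+1}$ and $b_{k+1}$ be $a_k+v_k$ and $b_k+w_k$, rounded to rational vectors within distance $1$.

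{\it Step 2: a typical realization.} Under $\PP^G_\pi$, given the answers before stage $k$, the matrix $\sqrt pX_k^\perp$ is standard Gaussian on its subspace. So $v_k$, $w_k$ and $a_k^\top X_k^\perp b_k$ are centered Gaussian. As long as $\|a_k\|,\|b_k\|=O(\sqrt p)$, the covariance matrices of $v_k$ and $w_k$ have norm $O(1)$ and traces $x^2e_k'-o(p)$ and $x^2e_k-o(p)$. The scalar $a_k^\top X_k^\perp b_k$ has variance $O(p)$.

Fix an even integer $\ell$ and $\varepsilon\in(0,1/2)$. By Gaussian concentration and induction on $k$, the following hold for all $k\le\ell$, outside an event of $\PP_\pi^G$-probability at most $e^{-cp}$:
\begin{itemize}
\item[(i)] $\big|\|v_k\|^2-x^2e_k'\big|$, $\big|\|w_k\|^2-x^2e_k\big|$ and $|a_k^\top X_k^\perp b_k|$ are at most $\varepsilon p$;
\item[(ii)] the projection of $v_k$ on the span of $U_1^{k+1},\dots,U_m^{k+1}$, $\bar X_kb_k$ and $Aa_k$ has norm at most $\varepsilon\sqrt p$;
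\item[(iii)] the projection of $w_k$ on the span of $\bigoplus_iV_i^{k+1}$, $\bar X_k^\top a_k$ and $A'b_k$ has norm at most $\varepsilon\sqrt p$.
\end{itemize}
Indeed, (i) keeps the norms of the iterates of order $\sqrt p$. The subspaces in (ii) and (iii) are known before stage $k$ and have dimension $o(p)$. The constant $c>0$ depends on $\ell,\varepsilon,m,x_1,\rho$, but not on $\delta$, which only affects how large $n$ must be.

These events involve $2(\ell+1)$ adaptive queries to each block. If $2(\ell+1)m\delta\le c/2$, consequence (a) of Lemma \ref{refine} shows that they fail with $\PP_\pi$-probability at most $e^{-cp/2}$. Since $\PP_\pi(\mathcal E)\ge1/2$, there is a matrix $X\in\mathcal E$, consistent with $\pi$, for which (i)--(iii) hold. We fix this matrix.

{\it Step 3: telescoping.} Write $\approx$ for equality up to $O(\varepsilon p)$, with constants depending only on $\ell,m,x_1,\rho$. Let $k<\ell$. By (ii) and (iii),
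$$
x\,v_k^\top Xb_k\approx\|v_k\|^2,\qquad x\,a_k^\top Xw_k\approx\|w_k\|^2,\qquad e_{k+1}\approx\gamma\|v_k\|^2,\qquad e'_{k+1}\approx\|w_k\|^2 .
$$
The cross terms $v_k^\top a_k$, $v_k^\top Aa_k$, $w_k^\top b_k$ and $w_k^\top A'b_k$ are $\approx0$. So is $v_k^\top\bar X_{k+1}w_k$, because block $i$ of $\bar X_{k+1}$ is $P_{i,k+1}X_i+P_{i,k+1}^\perp X_iQ_{i,k+1}$. Since $X_{k+1}^\perp$ annihilates $a_k$ and $b_k$, (i) gives
$$
v_k^\top Xw_k\approx v_k^\top X_{k+1}^\perp w_k\approx a_{k+1}^\top X_{k+1}^\perp b_{k+1}\approx0 .
$$
Let $\mathcal H_k=\mathcal H(a_k,b_k)$ and $E_k=x^2(e_k+e_k')/2$. Expanding, and using $A,A'\preceq\bI$ and (i), we obtain
\begin{align*}
\mathcal H_{k+1}-\mathcal H_k&\ge\tfrac12(\|v_k\|^2+\|w_k\|^2)-\frac{x^2}2(\gamma\|v_k\|^2+\|w_k\|^2)-O(\varepsilon p)\\
&\ge E_k-E_{k+1}-O(\varepsilon p).
\end{align*}
Also $e_{k+1}\approx\gamma x^2e_k'$ and $e'_{k+1}\approx x^2e_k$, so $E_\ell\approx(\gamma x^4)^{\ell/2}E_0$. Since $\mathcal H_\ell\le0$,
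$$
\mathcal H_0+E_0\le(\gamma x_1^4)^{\ell/2}x_1^2(1+\gamma)p+O(\varepsilon p).
$$
Now $\Gamma(a,b)=\gamma\|a\|^2+\|b\|^2-e_0-e_0'$, so \eqref{knowneq} says that $\mathcal H_0+E_0-x\,a^\top X^\perp b\le\xi'p$. By (i), $a^\top X^\perp b\approx0$. As $\gamma x_1^4$ stays below $1$, we obtain \eqref{knowneq} by choosing $\ell$, then $\varepsilon$, then $\delta_0$.

Finally, (i) gives $|a^\top\bar Xb|\le(2+\sqrt\gamma)\|a\|\|b\|+\varepsilon p$ for all $\|a\|^2+\|b\|^2\le p$. Taking $\|a\|^2=\|b\|^2=p/2$ bounds $\|\bar X\|$. \qed

\section{The unknown part at complex signal strength}\label{D}

\begin{lem}\label{complex}
For every $\eta>0$ there is $\kappa_\eta>0$, depending also on the law of the loadings, with the following property. Let $g\sim N(0,\bI_p)$, and let $0\le h\le e^{\delta p}$ be a function with $\E h(g)=1$. For $\zeta\in\mathbb C$ with $|\zeta|^2\le\kappa\le\kappa_\eta$, put
$$
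\Phi(u)=\E_g\big[h(g)\exp(\zeta\,u^\top g-\zeta^2\|u\|^2/2)\big].
$$
Then $\int|\Phi|^w\,d\mu_u\le2\exp\{w(\delta+\eta\kappa)p/2\}$ for $0<w\le1/(10M\kappa)$.
\end{lem}
{\bf Proof.} We first prove a bound of hypercontractive type. Let $\mu_u(S)=e^{-\sigma}>0$, and let $u,u'$ be independent with law $\mu_S=\mu_u(\cdot\,|\,S)$. We claim that for $\kappa\le\kappa_\eta$,
\begin{equation}\label{hyper}
\log\E e^{\kappa\,u^\top u'}\le\kappa(10M\sigma+\eta p).
\end{equation}

{\it One coordinate.} Let $\mu_1$ be the law of one loading. Let $(y,y')$ have a law $\nu$ on $\R^2$ with marginals $\nu_1,\nu_2$. Put $\mathcal I=\KL(\nu\|\nu_1\otimes\nu_2)$, $\mathcal K_j=\KL(\nu_j\|\mu_1)$ and $\mathcal K=\KL(\nu\|\mu_1\otimes\mu_1)=\mathcal I+\mathcal K_1+\mathcal K_2$. Clip $yy'$ to $[-A,A]$ and apply Pinsker's inequality:
$$
\E_\nu yy'\le\E_{\nu_1}y\;\E_{\nu_2}y'+A\sqrt{2\mathcal I}+(\E_\nu+\E_{\nu_1\otimes\nu_2})(|yy'|-A)_+ .
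$$
The variational formula for relative entropy gives $(\E_{\nu_j}y)^2\le2M\mathcal K_j$. It also bounds each of the two tail terms by
$$
2M\big\{\mathcal K+\log\E_{\mu_1\otimes\mu_1}e^{(|yy'|-A)_+/(2M)}\big\}.
$$
The logarithm tends to $0$ as $A\to\infty$. For a suitable $A=A(\eta)$ we get $\E_\nu yy'\le5M\mathcal K+A\sqrt{2\mathcal I}+\eta/2$. Choose $\kappa_\eta=\min\{\eta/(2A^2),1/(10M)\}$. Then for $\kappa\le\kappa_\eta$,
\begin{equation}\label{one}
\kappa\,\E_\nu yy'\le\mathcal I/2+5M\kappa\mathcal K+\kappa\eta .
\end{equation}

{\it All coordinates.} Now let $\nu$ be $\mu_S\otimes\mu_S$ tilted by $e^{\kappa u^\top u'}$, and let $\Delta=\KL(\nu\|\mu_S\otimes\mu_S)$. The left side of \eqref{hyper} equals $\kappa\E_\nu u^\top u'-\Delta$. Apply \eqref{one} to the law of $(u_j,u_j')$ given the earlier pairs, take expectations, and sum over $j$.

By the chain rule, the terms $\mathcal K$ sum to $\Delta+2\sigma$. By convexity, the terms $\mathcal K_1$ sum to at least the relative entropy of the first marginal of $\nu$ from $\mu_u$. This is at least $\sigma$, since that marginal is supported on $S$. The same holds for $\mathcal K_2$. So the terms $\mathcal I$ sum to at most $\Delta$, and
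$$
\kappa\E_\nu u^\top u'\le\Delta/2+5M\kappa(\Delta+2\sigma)+\kappa\eta p .
$$
Since $5M\kappa\le1/2$, this proves \eqref{hyper}.

{\it The moment bound.} The functions $g\mapsto\exp(\zeta u^\top g-\zeta^2\|u\|^2/2)$ have Hermitian inner products $e^{|\zeta|^2u^\top u'}$, and $\E h(g)^2\le e^{\delta p}$. Multiply each of them by the phase that makes $\Phi(u)$ nonnegative, and average over $\mu_S$. The Cauchy--Schwarz inequality and \eqref{hyper} give
$$
\int|\Phi|\,d\mu_S\le e^{\delta p/2}\big(\E e^{|\zeta|^2u^\top u'}\big)^{1/2}\le\exp\{(\delta+\eta\kappa)p/2+5M\kappa\sigma\}.
$$
Take $S=\{\log|\Phi|\ge(\delta+\eta\kappa)p/2+t\}$. It follows that $\mu_u(S)\le e^{-t/(5M\kappa)}\le e^{-2wt}$ for all $t\ge0$. Integrating this tail proves the lemma. \qed

\section{Completion of the proof}\label{E}

{\it Step 1: factorization.} Let $\pi\in\mathcal G$. By Lemma \ref{refine}, $Z_\pi$ is entire and
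\begin{equation}\label{factor}
Z_\pi(z;u,f)=\exp\Big\{z\,u^\top\bar Xf-\frac{z^2}2\Gamma^\circ(u,f)\Big\}\prod_{i=1}^m\Phi_i ,
\end{equation}
where
\begin{align*}
\Gamma^\circ(u,f)&=p^{-1}\sum_i\big(\|P_iu\|^2\|f^{(i)}\|^2+\|P_i^\perp u\|^2\|Q_if^{(i)}\|^2\big),\\
\Phi_i&=\E_\pi\exp\Big\{z\,u^\top P_i^\perp X_iQ_i^\perp f^{(i)}-\frac{z^2}{2p}\|P_i^\perp u\|^2\|Q_i^\perp f^{(i)}\|^2\Big\}.
\end{align*}
Fix $f$ and use consequence (b) of Lemma \ref{refine}. It shows that $\Phi_i$, as a function of $u$, has the form in Lemma \ref{complex}, with $\zeta=z\|Q_i^\perp f^{(i)}\|/\sqrt p$ and with $h(g)$ depending only on $P_i^\perp g$. In particular, $0\le\Phi_i\le e^{\delta p}$ for real $z$.

{\it Step 2: the set $B_\pi$.} Let $\mathcal R_u$ and $\mathcal R_f$ be the Legendre transforms of the log moment generating functions of the two laws in Condition C1. Both are at least $y^2/(2M)$ for all $y$. Since the variances are $1$, both are at least $\sqrt{1-c_1}\,y^2/2$ on some interval $|y|\le y_0$. Define
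$$
\alpha=(1-c_1)^{-1/2},\qquad4M\tau=\min\{1,\ \beta y_0^2,\ c_1/x_1^2\}.
$$
Let $\tilde U$ be spanned by the $U_i$ and the columns of $\bar X$. Let $\tilde V$ be spanned by $\bigoplus_iV_i$ and the rows of $\bar X$. Both have dimension $o(p)$, uniformly in $\pi$. So their balls of radius $2\sqrt{p+n}$ can be partitioned into $e^{o(p)}$ cells of diameter $o(\sqrt p)$. Using orthonormal bases obtained by Gram--Schmidt, this can be done measurably in $\pi$.

A {\it box} is the set of $(u,f)$ whose projections on $\tilde U$ and $\tilde V$ lie in a given pair of cells. The $e^{o(p)}$ boxes cover $\mathcal B$. Let $B_\pi$ be the union of the boxes $E$ with $\mu(E)\ge e^{-2\tau p}$. Then \eqref{m1} holds for large $n$.

Fix such a box, and let $(a,b)$ be the mean of $(u,f)$ under $\mu(\cdot\,|\,E)$. Jensen's inequality gives $\E e^{v^\top u+w^\top f}\ge\mu(E)e^{v^\top a+w^\top b}$ for all $v,w$. Optimizing over $v,w$,
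\begin{equation}\label{cost}
-\log\mu(E)\ge\sum_j\mathcal R_u(a_j)+\sum_t\mathcal R_f(b_t)\ge\frac{\|a\|^2+\|b\|^2}{2M}.
\end{equation}
Hence $\|a\|^2+\|b\|^2\le4M\tau p\le p$. Let $I$ and $J$ be the sets of coordinates of $a$ and $b$ that exceed $y_0$ in absolute value. Then $|I|,|J|\le\beta p$, and the first inequality in \eqref{cost} gives
\begin{equation}\label{cost2}
-\log\mu(E)\ge\sqrt{1-c_1}\,\{q_I(a)+q_J(b)\}.
\end{equation}
On $E\cap\mathcal B$, the projections of $u-a$ on $\tilde U$ and of $f-b$ on $\tilde V$ have norm $o(\sqrt p)$. Therefore, uniformly,
\begin{equation}\label{approx}
u^\top\bar Xf=a^\top\bar Xb+o(p),\qquad
\Gamma^\circ(u,f)=\Gamma(a,b)-p^{-1}\sum_i\|P_ia\|^2\|Q_ib^{(i)}\|^2+o(p).
\end{equation}
The subtracted term lies between $0$ and $4M\tau\|b\|^2$.

{\it Step 3: real strengths.} Let $z=x\in[0,x_1]$. By \eqref{approx}, Lemma \ref{known} and $4M\tau x_1^2\le c_1$, the exponent in \eqref{factor} is at most
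$$
q_I(a)+q_J(b)-\frac{c_1}2(\|a\|^2+\|b\|^2)+\xi'p+o(p)\le(1-c_1)\{q_I(a)+q_J(b)\}+\xi'p+o(p)
$$
on $E\cap\mathcal B$. After multiplication by $\alpha$, the main term is at most $-\log\mu(E)$ by \eqref{cost2}. Summing over the boxes gives
\begin{equation}\label{real}
\int_{B_\pi}Z_\pi(x)^\alpha\,d\mu^\circ\le\exp\{\alpha(\xi'+m\delta)p+o(p)\}.
\end{equation}

{\it Step 4: complex strengths.} Let $|z|\le R_0$. By \eqref{approx} and $\|\bar X\|\le3+\sqrt\gamma$, the exponent in \eqref{factor} has modulus at most $C_2(\|a\|^2+\|b\|^2)+o(p)$ on $E\cap\mathcal B$. Here $C_2$ depends only on $x_1$ and $\rho$. Put
$$
r=\min\Big\{\frac12,\ \frac1{4MC_2},\ \frac\rho{40MR_0^2}\Big\}.
$$
By \eqref{cost}, the $2r$th power of the modulus of the exponential in \eqref{factor} has $\mu^\circ$-integral at most $e^{o(p)}$ over $B_\pi$.

On $\mathcal B$, each $\Phi_i$ has $|\zeta|^2\le\kappa=2R_0^2/(\rho m)$ for large $n$, and $2rm\le1/(10M\kappa)$. Suppose that $\kappa\le\kappa_\eta$. For each $f$ allowed by $\mathcal B$, H\"older's inequality and Lemma \ref{complex} give
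$$
\int\prod_i|\Phi_i|^{2r}d\mu_u\le\prod_i\Big(\int|\Phi_i|^{2rm}d\mu_u\Big)^{1/m}\le2\exp\{r(m\delta+2\eta R_0^2/\rho)p\}.
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{cplx}
\int_{B_\pi}|Z_\pi(z)|^r\,d\mu^\circ\le\exp\{(m\delta+2\eta R_0^2/\rho)p+o(p)\}.
\end{equation}

{\it Step 5: choice of constants.} The constants $\alpha,r,\tau$ depend only on $x_1$, $\rho$ and the two laws. Given $\xi$, take $\eta=\xi\rho/(6R_0^2)$, and then $m_0$ so that $2R_0^2/(\rho m_0)\le\kappa_\eta$. For $m\ge m_0$, take $\xi'=\xi/(3\alpha)$ and $\delta=\min\{\delta_0,\xi/(3\alpha m)\}$, with $\delta_0$ from Lemma \ref{known}. Then \eqref{real} and \eqref{cplx} give \eqref{m2} and \eqref{m3} for large $n$. \qed

\section*{References}
\begin{description}\small\itemsep0pt
\item Alon, N., Matias, Y. and Szegedy, M. (1999). The space complexity of approximating the frequency moments. {\it J. Comput. System Sci.} 58.
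\item Bai, J. and Ng, S. (2002). Determining the number of factors in approximate factor models. {\it Econometrica} 70.
\item Baik, J., Ben Arous, G. and P\'ech\'e, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. {\it Ann. Probab.} 33.
\item Bandeira, A. S., Kunisky, D. and Wein, A. S. (2020). Computational hardness of certifying bounds on constrained PCA problems. {\it ITCS}.
\item Banks, J., Moore, C., Vershynin, R., Verzelen, N. and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. {\it IEEE Trans. Inform. Theory} 64.
\item Benaych-Georges, F. and Nadakuditi, R. R. (2012). The singular values and vectors of low rank perturbations of large rectangular random matrices. {\it J. Multivariate Anal.} 111.
\item Berthet, Q. and Rigollet, P. (2013). Computational lower bounds for sparse PCA. arXiv:1304.0828.
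\item Bolthausen, E. (2014). An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. {\it Comm. Math. Phys.} 325.
\item Celentano, M. (2024). Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy. {\it Ann. Probab.} 52.
\item Celentano, M., Montanari, A. and Wu, Y. (2020). The estimation error of general first order methods. {\it COLT}.
\item Chakrabarti, A. and Regev, O. (2012). An optimal lower bound on the communication complexity of gap-Hamming-distance. {\it SIAM J. Comput.} 41.
\item Dudeja, R. and Hsu, D. (2024). Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. {\it Ann. Statist.} 52.
\item Fan, J., Guo, J. and Zheng, S. (2019). Estimating number of factors by adjusted eigenvalues thresholding. arXiv:1909.10710.
\item Garg, S., Hastings, J., Pabbaraju, C. and Sharan, V. (2026). A unified approach to memory-sample tradeoffs for detecting planted structures. arXiv:2603.00770.
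\item G\"o\"os, M., Pitassi, T. and Watson, T. (2017). Query-to-communication lifting for BPP. {\it FOCS}.
\item Hopkins, S. B. (2018). {\it Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University.
\item Hsieh, J.-T., Kane, D. M., Kothari, P. K., Li, J., Mohanty, S. and Tiegel, S. (2026). Rigorous implications of the low-degree heuristic. arXiv:2601.05850.
\item Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636.
\item Lesieur, T., Krzakala, F. and Zdeborov\'a, L. (2015). Phase transitions in sparse PCA. {\it ISIT}.
\item Moitra, A. and Wein, A. S. (2023). Precise error rates for computationally efficient testing. arXiv:2311.00289.
\item Nagda, A. and Wein, A. S. (2026). From weak to strong testing in Gaussian models. arXiv:2609.36050.
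\item Onatski, A. (2010). Determining the number of factors from empirical distribution of eigenvalues. {\it Rev. Econ. Stat.} 92.
\item Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. {\it Ann. Statist.} 41.
\item Pensia, A., Gupta, D., Verchand, K. A., Sharan, V. and Vedantam, A. (2026). Memory-sample tradeoffs in high-dimensional statistics. arXiv:2612.42591.
\item Perry, A., Wein, A. S., Bandeira, A. S. and Moitra, A. (2018). Optimality and sub-optimality of PCA I: spiked random matrix models. {\it Ann. Statist.} 46.
\item Shamir, O. (2014). Fundamental limits of online and distributed algorithms for statistical learning and estimation. {\it NIPS}.
\item Simchowitz, M., El Alaoui, A. and Recht, B. (2018). Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. {\it STOC}.
\item Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. {\it Geom. Funct. Anal.} 6.
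\item Vidick, T. (2012). A concentration inequality for the overlap of a vector on a large set, with application to the communication complexity of the gap-Hamming-distance problem. {\it Chicago J. Theoret. Comput. Sci.}
\end{description}

\end{document}
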